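\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,esint}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Esg}{\mathcal{E}^{\mathrm{sg}}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
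\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Minimizing $p$-harmonic maps with arbitrary fundamental group]
{Limiting behavior of minimizing $p$-harmonic maps as $p$ goes to $2$ in any dimension and with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-minimizer, homotopical Plateau problem, stationary varifold, non-Abelian fundamental group, singular set}
\subjclass[2020]{58E20, 49J45, 49Q20, 35B25}

\begin{document}

\begin{abstract}
We consider minimizing $p$-harmonic maps from a bounded Lipschitz domain of $\R^m$, $m\ge3$, into an arbitrary closed Riemannian manifold, with a fixed boundary datum in $W^{1/2,2}$. As $p\nearrow2$, the rescaled minimal energy converges to the value of a homotopical Plateau problem in codimension two. Inside the domain, the whole rescaled energy concentrates on a stationary rectifiable varifold with quantized density, whose support is the Hausdorff limit of the codimension-two singular sets of the minimizers. When the fundamental group of the target is finite, the maps satisfy a uniform weak-type estimate and converge to a singular harmonic map, in every dimension. For a general target this last conclusion is false: we construct a three-dimensional example in which the minimizers are unbounded in $W^{1,1}_{\loc}$.
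\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^m$, $m\ge3$, be a bounded Lipschitz domain, let $\NN\subset\R^\nu$ be a compact connected smooth Riemannian manifold without boundary, and let $g\in W^{1/2,2}(\partial\Omega,\NN)$. If $\NN$ is not simply connected, $g$ may have no extension $\Omega\to\NN$ of finite Dirichlet energy, and then it has no minimizing harmonic extension. Extensions in $W^{1,p}(\Omega,\NN)$ exist for every $p\in(1,2)$ \cite{HL}. One can therefore set
\[
 \mu_p[u]=(2-p)\frac{|Du|^p}{p}\,dx,\qquad
 \ee_p(\Omega,g)=\min\bigl\{\mu_p[u](\Omega): u\in W^{1,p}(\Omega,\NN),\ u=g\text{ on }\partial\Omega\bigr\},
\]
and ask what happens to the minimizers as $p\nearrow2$.

On planar domains the answer is known for the circle \cite{HL95} and for every target \cite{VV}: the minimizers subconverge to a harmonic map with finitely many singular points. In higher dimensions the available results rely on one of two assumptions on $\pi_1(\NN)$.

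The first assumption is that $\pi_1(\NN)$ is \emph{Abelian}. Stern \cite{Stern} studied stationary $p$-harmonic maps into the circle. Caselli, Freguglia and Picenni \cite{CFP} for spheres, and Canevari, Le, Oliver-Bonafoux and Orlandi \cite{CLOO} for Abelian fundamental groups, proved that the rescaled energy $\Gamma$-converges to the mass of flat chains. As is pointed out in \cite{CLOO,CO}, this approach has no non-Abelian counterpart, because the coefficients of a chain must commute.

The second assumption is that $\pi_1(\NN)$ is \emph{finite}. For $m=3$, Bulanyi, Van Schaftingen and Van Vaerenbergh \cite[Theorem~1.1]{BVV} proved that the energy concentrates on a locally finite stationary network of segments, that this network locally solves a homotopical Plateau problem, and that the minimizers subconverge in $W^{1,q}_{\loc}$, $q<2$, to a map which is locally minimizing outside the network. They conjectured that the singular sets of the minimizers converge to the network in the Hausdorff distance. Their work builds on that of Canevari \cite{Can} on the Landau--de Gennes model. For Ginzburg--Landau-type functionals, and again for finite $\pi_1(\NN)$, Canevari, Fu and Wang recently obtained the stationary varifold and the convergence of the maps in all dimensions \cite{CFW1}, and the Plateau property in dimension three \cite{CFW2}.

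In this paper we make neither assumption. Our statements use the following notions. For $\gamma\in\pi_1(\NN)$, let $\lambda(\gamma)$ be the least length of a loop freely homotopic to $\gamma$. The \emph{singular energy} \cite{MRV} is
\[
 \Esg(\gamma)=\min\Bigl\{\sum_{j=1}^k\frac{\lambda(\gamma_j)^2}{4\pi}:\ \gamma=\gamma_1\cdots\gamma_k\text{ in }\pi_1(\NN)\Bigr\}.
\]
For a Sobolev map $u$, let $\Sigma(u)$ be the relatively closed set of points that have no neighborhood in which $u$ is of class $W^{1,2}$. Each loop $c$ that avoids $\Sigma(u)$ determines a conjugacy class $u_\#c$ in $\pi_1(\NN)$; see Section~\ref{ss:sing}. When an $(m-2)$-plane is attached to a point $x$, we write $c_{x,r}$ for the circle of center $x$ and radius $r$ normal to it.

\begin{defn}\label{d:adm}
Let $\Gamma$ be an $(m-2)$-dimensional $C^1$ submanifold which is relatively closed in some open set $O\subset\Omega$. Let $v$ belong to $W^{1,q}(\Omega,\NN)$ for all $q<2$ and have trace $g$. The pair $(\Gamma,v)$ is \emph{admissible} if $v\in W^{1,2}_{\loc}(O\setminus\Gamma)$, the measures $\mu_q[v]$ stay bounded as $q\nearrow2$, and all their weak* limit points on $\overline\Omega$ are concentrated on $\Gamma$. We set
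\[
 \MM(\Gamma,v)=\int_\Gamma\lim_{r\to0}\Esg(v_\#c_{x,r})\,d\HH^{m-2}(x),\qquad
 \mm(\Omega,g)=\inf\{\MM(\Gamma,v):(\Gamma,v)\text{ admissible}\}.
\]
\end{defn}

The typical example is an extension with $|Dv|\le C/\dist(\cdot,K)$, where $K$ is a finite $(m-2)$-dimensional polyhedron whose open top-dimensional faces lie in $\Omega$, and $\Gamma$ is the union of these faces. Thus $\mm(\Omega,g)$ is the value of a homotopical Plateau problem of the kind considered in \cite{BVV}. Our main result holds for every target.

\begin{theorem}\label{t:main}
For every $m\ge3$, $\Omega$, $\NN$ and $g$ as above,
\begin{equation}\label{e:main}
 \lim_{p\nearrow2}\ee_p(\Omega,g)=\mm(\Omega,g)\le C(\Omega,\NN)\,|g|^2_{W^{1/2,2}(\partial\Omega)}.
\end{equation}
Let $p_n\nearrow2$ and let $u_n$ be minimizing $p_n$-harmonic maps with trace $g$. Along a subsequence, $\mu_{p_n}[u_n]$ converges weakly* on $\overline\Omega$ to a measure $\mu_*$ of mass $\mm(\Omega,g)$, and $S_*=\Omega\cap\supp\mu_*$ has the following properties.
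\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sigma(u_n)\to S_*$ in the Hausdorff distance, locally in $\Omega$.
\item $S_*$ is countably $(m-2)$-rectifiable, $\HH^{m-2}(S_*)<\infty$, and $\mu_*\mres\Omega=\theta\,\HH^{m-2}\mres S_*$. For $\HH^{m-2}$-a.e.\ $x\in S_*$ and every small $r>0$,
\[
 \theta(x)=\Esg\bigl((u_n)_\#c_{x,r}\bigr)>0\quad\text{for all large }n.
\]
\item The rectifiable varifold with support $S_*$ and multiplicity $\theta$ is stationary in $\Omega$, and it is the limit of the rescaled stress-energy tensors of the maps $u_n$.
\item If $m=3$, then $S_*$ is a locally finite union of segments, on each of which $\theta$ is constant.
\end{enumerate}
\end{theorem}

By (ii), the limit measure has no diffuse part in $\Omega$, although such a part is present in Stern's theorem on stationary maps.

Assertion (i) proves the conjecture of \cite{BVV} inside $\Omega$ for the codimension-two part of the singular set. Indeed, by $\eps$-regularity, $\Sigma(u_n)$ is contained in the singular set of $u_n$ and contains $\HH^{m-2}$-almost all of it. The remaining singular points have to be discarded: if $g$ is the identity of $\Sph^2=\partial B^3_1$, then $S_*=\emptyset$ but no minimizer is continuous.

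Our second result concerns the maps themselves.

\begin{theorem}\label{t:finite}
Assume in addition that $\pi_1(\NN)$ is finite.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $s>2$, $p_0<2$ and $C$, depending only on $m$ and $\NN$, such that every minimizing $p$-harmonic map $u$ in a ball $B_{2r}$, with $p_0\le p<2$, satisfies
\[
 |\{x\in B_r:|Du(x)|>t\}|\le C\mu_p[u](B_{2r})\,t^{-p}+Cr^m(rt)^{-s}\qquad\text{for all }t>0.
\]
\item Along a further subsequence, $u_n\to u_*$ in $W^{1,q}_{\loc}(\Omega)$ for all $q<2$ and in $W^{1,2}_{\loc}(\Omega\setminus S_*)$. The map $u_*$ minimizes the Dirichlet energy on every open set $K\Subset\Omega\setminus S_*$, and $Du_*\in L^{2,\infty}_{\loc}(\Omega)$. Moreover, $\theta(x)=\Esg((u_*)_\#c_{x,r})$ for $\HH^{m-2}$-a.e.\ $x\in S_*$ and small $r$.
\item Let $f\in C^\infty(\Omega)$ and let $\{f\le t_0\}$ be compact. For a.e.\ $t<t_0$ and every component $\Omega'$ of $\{f<t\}$, we have $u_*|_{\partial\Omega'}\in W^{1/2,2}(\partial\Omega',\NN)$ and
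\[
 \int_{S_*\cap\Omega'}\theta\,d\HH^{m-2}=\mm(\Omega',u_*|_{\partial\Omega'}).
\]
\end{enumerate}
\end{theorem}

The convergence outside $S_*$ is the $p$-harmonic counterpart of the result of \cite{CFW1}. Estimate (i) is the endpoint of the interior $L^q$ estimates of \cite{BVV}, which follow from it by integration in $t$ and a Whitney covering. Weak $L^2$ cannot be replaced by $L^2$, since $\theta>0$ forces $\Sigma(u_*)=S_*$.

In view of Theorem~\ref{t:main} and of the planar case, one might expect the maps to be compact for every target. This is false.

\begin{theorem}\label{t:counter}
There exist a closed four-dimensional Riemannian manifold $\NN$, a rectangular box $\Omega\subset\R^3$, a map $g\in W^{1/2,2}(\partial\Omega,\NN)$ and a compact set $K\subset\Omega$ such that any minimizing $p$-harmonic maps $u_p$ with trace $g$ satisfy
\[
 \lim_{p\nearrow2}\int_K|Du_p|\,dx=+\infty .
\]
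\end{theorem}

Thus the description of the concentration set in \cite[Theorem~1.1]{BVV} survives the removal of both of its hypotheses, while the interior estimates extend to all dimensions but not to all targets. We do not determine which infinite groups give compactness. Nor do we treat gradient estimates up to the boundary, or the structure of $\mu_*\mres\partial\Omega$; for $m=3$ and finite $\pi_1(\NN)$, these are studied in \cite{BVV} under additional assumptions on $\Omega$ and $g$.

The proofs in \cite{BVV,Can,CFW1} rest on an $\eta$-compactness lemma, which uses the compactness of the universal covering. Theorem~\ref{t:counter} shows that its conclusion is lost in general, so we argue differently.

In Section~\ref{s:sing} we show that a minimizer with small rescaled energy is of class $W^{1,2}$, with no uniform bound on the norm. The use of dimension reduction for this purpose follows Stern's treatment of the circle \cite{Stern}, and the iterated covering is in the spirit of \cite{CN}.

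In Section~\ref{s:comp}, which is the main step, we turn a single map $u_n$ into a competitor for all exponents $q$ with $2-q\ll2-p_n$. At these exponents, everything in $u_n$ that is not topological has negligible cost. The construction combines the projection method of \cite{HL,HKL}, a choice of mollification scale related to Nguyen's inequality \cite{Ng}, and a replacement in thin cylinders modeled on \cite{Can,BVV}.

In Section~\ref{s:proof}, a weighted auxiliary problem moves the energy away from the boundary, where no monotonicity formula is available, and Theorem~\ref{t:main} follows. Theorems~\ref{t:finite} and~\ref{t:counter} are proved in Sections~\ref{s:finite} and~\ref{s:counter}.

\section{Preliminaries}

\subsection{Conventions and notation}
Exponents lie in $[3/2,2)$. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $\Omega$ and $\NN$. We write $\omega$ for the volume of the unit ball of $\R^{m-2}$ and $A_\delta$ for the open $\delta$-neighborhood of a set $A$. We abbreviate $\ee_p=\ee_p(\Omega,g)$ and $\mm=\mm(\Omega,g)$.

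We fix a closed ball $\BB\subset\R^\nu$ centered at $0$ and containing $\NN$. We denote by $U_0$ the harmonic extension of $g$ to $\Omega$, continued to a map in $W^{1,2}(\R^m,\BB)$. It satisfies $\int_\Omega|DU_0|^2\le C|g|^2_{W^{1/2,2}}$.

Relatively closed sets $\Sigma_n$ converge to $S$ locally in an open set $O$ if, for every compact $K\subset O$ and every $\delta>0$, we have $\Sigma_n\cap K\subset S_\delta$ and $S\cap K\subset(\Sigma_n)_\delta$ for large $n$. Every sequence has a subsequence that converges in this sense.

\subsection{The singular energy}\label{ss:sing}
Since $\NN$ is compact, only finitely many free homotopy classes contain a loop of length at most a given number. Hence the minimum defining $\Esg$ is attained, and $\Esg$ takes finitely many values in each bounded interval. In particular there is $d_0>0$ such that $\Esg(\gamma)\ge d_0$ for $\gamma\ne1$. The function $\Esg$ is subadditive and invariant under conjugation and inversion, so it is also defined on loops.

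A map in $W^{1,2}(B,\NN)$, where $B$ is a ball, has a $W^{1,2}$ lifting to the universal covering $\widetilde\NN$, unique up to a deck transformation \cite[Theorem~1]{BC}. Continuing these liftings along a loop $c$ in $\Omega\setminus\Sigma(u)$ defines the conjugacy class $u_\#c$. It depends only on the free homotopy class of $c$ in $\Omega\setminus\Sigma(u)$. By Fubini's theorem, it is the class of the continuous loop $u\circ c$ for almost every member of the families of circles used below.

\subsection{Retraction onto the target}
We use the retraction of Hardt and Lin \cite[Section~6]{HL}. There are $\delta_0>0$, a compact set $X$ disjoint from $\NN_{4\delta_0}$ and contained in finitely many affine planes $X_l$ of codimension two, and a locally Lipschitz map $P:3\BB\setminus X\to\NN$. This map is the nearest point retraction on $\NN_{4\delta_0}$ and satisfies $|DP|\le C/\dist(\cdot,X)$. (It is obtained by extending the nearest point retraction to the vertices and edges of a fine grid, and then homogeneously to the other cells.) If $\NN$ is simply connected, the planes can be taken of codimension three.

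Fix a smooth function $\chi:\R^\nu\to[0,1]$ equal to $0$ on $\NN_{\delta_0}$ and to $1$ outside $\NN_{2\delta_0}$. For $|a|<\delta_0$ set $P_a(y)=P(y+\chi(y)a)$. Then $P_a=P$ on $\NN_{\delta_0}$ and
\begin{equation}\label{e:DP}
 |DP_a(y)|\le C+C\chi(y)\sum_l\dist(y+a,X_l)^{-1}.
\end{equation}
Averaging over $a$ gives the following statement \cite[Theorem~6.2]{HL}. If $U\in W^{1,p}(O,\BB)$ has an $\NN$-valued trace, then some $v\in W^{1,p}(O,\NN)$ with the same trace satisfies
\begin{equation}\label{e:HL}
 \int_O|Dv|^p\le\frac{C}{2-p}\int_O|DU|^p .
\end{equation}
The factor $1/(2-p)$ can be omitted when $\NN$ is simply connected.

We need a version of \eqref{e:HL} in which one map serves all exponents, and in which only the part of $U$ lying far from $\NN$ is counted. Set
\[
 \DD(U,E)=\int_E\chi(U)|DU|^2\,dx .
\]

\begin{lemma}\label{l:proj}
Let $O$ be a bounded Lipschitz domain, let $U\in W^{1,2}(O,\BB)$ have an $\NN$-valued trace, and let $\eps>0$. There is a pair $(\Gamma,v)$, admissible for $O$ and the trace of $U$, such that
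\[
 \limsup_{q\nearrow2}\mu_q[v](O)\le C(\NN)\,\DD(U,O)+\eps .
\]
\end{lemma}

\begin{proof}
The quantity $\DD(\cdot,O)$ is continuous for strong $W^{1,2}$ convergence. By the Meyers--Serrin approximation, which preserves the trace, we may therefore assume that $U$ is smooth in $O$, with values in $2\BB$. Put $d_l=\dist(U+a,X_l)$ and, for a finite measure $\sigma$ on $O$,
\[
 M_\sigma(a)=\sum_l\sup_{s>0}s^{-2}\sigma(\{d_l<s\}).
\]
Up to a constant, each term is the maximal function of a planar measure of mass $\sigma(O)$, evaluated at a projection of $a$. By the Hardy--Littlewood inequality, the set of $a$ with $|a|<\delta_0$ and $M_\sigma(a)>\Lambda$ has measure at most $C\sigma(O)/\Lambda$.

Let $N_0=O$, let $\sigma_0=\chi(U)|DU|^2dx$, and for $j\ge1$ let $\sigma_j$ be the restriction of $\sigma_0$ to a boundary layer $N_j$ so thin that $\sigma_j(O)\le4^{-j}$. By the preceding bound, the Borel--Cantelli lemma, and the theorems of Fubini and Sard, we can choose $a$ such that:
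\begin{itemize}
\item $M_{\sigma_0}(a)\le C\DD(U,O)$ and $M_{\sigma_j}(a)\to0$;
\item $1/d_l\in L^1(O)$ for all $l$;
\item $U+a$ is transversal to the planes $X_l$ and to their pairwise intersections.
\end{itemize}
Let $v=P_a\circ U$. For $b\ge0$ and $d>0$ we have $b^q\le b^2d^{(2-q)/2}+d^{-q/2}$. Taking $b=\chi(U)|DU|/d_l$ and using \eqref{e:DP}, we obtain
\[
 \int_{N_j}|Dv|^q\le C\int_O|DU|^q+C\sum_l\Bigl(\int d_l^{-2+(2-q)/2}\,d\sigma_j+\int_Od_l^{-q/2}\Bigr)
 \le C'+\frac{CM_{\sigma_j}(a)}{2-q},
\]
where $C'$ does not depend on $q$. The case $j=0$ gives the stated estimate. Letting $j\to\infty$ shows that the limit points of $\mu_q[v]$ do not charge $\partial O$. Since $|v-U|\le C\dist(U,\NN)$, the maps $v$ and $U$ have the same trace.

By transversality, the sets $\Gamma_l=\{d_l=0\}$ are smooth $(m-2)$-dimensional submanifolds, their pairwise intersections are $\HH^{m-2}$-negligible, and locally $|Dv|$ is at most a constant times $1+\sum_l\dist(\cdot,\Gamma_l)^{-1}$. Hence, in $O$, the limit points of $\mu_q[v]$ are absolutely continuous with respect to $\HH^{m-2}\mres\bigcup_l\Gamma_l$. We take for $\Gamma$ the set of points that lie on exactly one $\Gamma_l$.
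\end{proof}

\subsection{Insertion of a collar}

\begin{lemma}\label{l:collar}
Let $g_n\to g$ and $g_n'\to g$ in $W^{1/2,2}(\partial\Omega,\NN)$, let $p_n\nearrow2$, and let $u_n\in W^{1,p_n}(\Omega,\NN)$ have trace $g_n$ and bounded $\mu_{p_n}[u_n](\Omega)$. Given $\eps>0$ and a compact set $K\subset\Omega$, there are a relative neighborhood $N$ of $\partial\Omega$ in $\overline\Omega$ and maps $\hat u_n\in W^{1,p_n}(\Omega,\NN)$ with trace $g_n'$ such that $\hat u_n=u_n$ on $K$ and, for large $n$,
\[
 \mu_{p_n}[\hat u_n](N)\le\eps,\qquad \mu_{p_n}[\hat u_n](\Omega)\le\mu_{p_n}[u_n](\Omega)+\eps .
\]
\end{lemma}

\begin{proof}
Since $\Omega$ is Lipschitz, there is a smooth compactly supported vector field which is uniformly transversal to $\partial\Omega$, points inward and vanishes near $K$. If $\phi_s$ is its flow, then $(y,s)\mapsto\phi_s(y)$ gives bilipschitz coordinates $\partial\Omega\times(0,t_0)$ on a boundary layer \cite{HMT}.

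For small $t$, put $\hat u_n=u_n\circ\phi_t^{-1}$ on $\phi_t(\Omega)$. This multiplies the energy by at most $1+O(t)$. Let $V_n$ and $V_n'$ be the harmonic extensions of $g_n$ and $g_n'$. On $N=\overline\Omega\setminus\phi_t(\overline\Omega)$ consider
\[
 W_n(y,s)=\Bigl(1-\frac st\Bigr)V_n'(y,\min\{s,t-s\})+\frac st\,V_n(y,\min\{s,t-s\}).
\]
Its traces at $s=0$ and $s=t$ are $g_n'$ and $g_n$. Since $V_n,V_n'\to U_0$ in $W^{1,2}(\Omega)$, the limit of $\int_N|DW_n|^2$ is at most a fixed multiple of $\int_N|DU_0|^2$, which tends to $0$ with $t$. We define $\hat u_n$ on $N$ by applying \eqref{e:HL} to $W_n$.
\end{proof}

\section{Lower bounds for the energy}

The first lemma is a variant of \cite[Proposition~3.3]{BVV} and of the estimates of \cite{VV}. We include the proof, which is the ball construction of Jerrard \cite{Jer} and Sandier \cite{San}, because we need it uniformly over all homotopy classes.

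\begin{lemma}\label{l:2d}
There are constants $\kappa_p$, depending only on $p$ and $\NN$ and tending to $1$ as $p\nearrow2$, with the following property. Let $D\subset\R^2$ be a disk or a rectangle, let $\delta>0$, and let $u\in W^{1,p}(D,\NN)$ have a trace $b\in W^{1,p}(\partial D,\NN)$. Then
\[
 \kappa_p\,\delta^{2-p}\,\Esg(b)^{p-1}\le\frac{2-p}{p}\Bigl(\int_D|Du|^p+\delta\int_{\partial D}|b'|^p\Bigr).
\]
\end{lemma}

\begin{proof}
Assume that $d=\Esg(b)>0$. Extend $u$ to $D_\delta$ by composing $b$ with the nearest point projection onto $\overline D$. This adds at most $\delta\int_{\partial D}|b'|^p$ to $\int|Du|^p$. By Bethuel's density theorem \cite[Theorem~2]{Bet}, in the form \cite[Theorem~3.2]{BVV}, the extended map is a strong limit of maps that coincide with it near $\partial D_\delta$ and are continuous outside a finite subset of $D_{\delta/2}$. So we may assume that $u$ is such a map.

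On a circle of radius $t$ whose image has singular energy $d'>0$, H\"older's inequality gives
\[
 \int\frac{|Du|^p}{p}\ge\frac{(4\pi d')^{p/2}}{p\,(2\pi t)^{p-1}}\ge k_p\Bigl(\frac{d'}{t}\Bigr)^{p-1},
 \qquad k_p=\frac{(4\pi)^{p/2}d_0^{1-p/2}}{p\,(2\pi)^{p-1}}\longrightarrow1 .
\]
Start with disjoint closed disks centered at the singular points, with small total radius $R_0$. Suppose that at some stage the disks have radii $r_i$, total radius $R$, and boundary singular energies $d_i$. By subadditivity $\sum d_i\ge d$, so $d_i/r_i\ge d/R$ for some $i$. Increase this radius by $\eps r_i$, stopping earlier if the disk touches another one or if the total radius reaches $\delta/4$. If the increase is $s$, the new annulus carries energy at least
\[
 (1+\eps)^{1-p}k_p\int_R^{R+s}(d/t)^{p-1}\,dt .
\]
Whenever two disks meet, replace them by a disk that contains both and whose radius is the sum of their radii. After finitely many steps the total radius is $\delta/4$. The annuli are disjoint and lie in $D_\delta$. Summing, and letting $\eps$ and $R_0$ tend to $0$, we obtain the lemma with $\kappa_p=4^{p-2}k_p$.
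\end{proof}

\begin{defn}\label{d:conf}
A \emph{configuration} $((u_n),\mu,F)$ consists of maps $u_n\in W^{1,p_n}(\Omega,\NN)$ with trace $g$, where $p_n\nearrow2$, a finite measure $\mu$ which is the weak* limit of $\mu_{p_n}[u_n]$ on $\overline\Omega$, and a compact set $F$ with $\partial\Omega\subset F\subset\overline\Omega$. We require that each compact subset of $\Omega\setminus F$ be disjoint from $\Sigma(u_n)$ for large $n$.

A point $x\in F\cap\Omega$ is \emph{flat}, with a given $(m-2)$-plane $T\ni x$, if $\dist(x',T)=o(|x'-x|)$ as $x'\to x$ in $F$. The small circles $c_{x,r}$ normal to $T$ are then homotopic to each other in $\Omega\setminus F$, and we define
\[
 \vartheta(x)=\limsup_{n\to\infty}\Esg\bigl((u_n)_\#c_{x,r}\bigr)\qquad(r\text{ small}).
\]
\end{defn}

Near a flat point we use coordinates $(z,y)\in\R^2\times\R^{m-2}$ centered at $x$, with $T=\{z=0\}$. Given $\eps\in(0,1/20)$, for every small $r$ we have, with $\rho=\eps r$,
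\begin{equation}\label{e:flat}
 F\cap\overline B_r(x)\subset\{|z|<\rho\}.
\end{equation}
In particular, the following set is a compact subset of $\overline B_r(x)\setminus F$:
\begin{equation}\label{e:shell}
 \{\rho\le|z|\le2\rho,\ |y|\le r-2\rho\}.
\end{equation}

\begin{lemma}\label{l:low}
At each flat point of a configuration, $\vartheta(x)\le\liminf_{r\to0}\mu(\overline B_r(x))/(\omega r^{m-2})$.
\end{lemma}

\begin{proof}
For large $n$, almost all circles $\{|z|=\rho_1\}\times\{y\}$ in the set \eqref{e:shell} are mapped by $u_n$ to loops of the same class $\gamma_n=(u_n)_\#c_{x,\rho}$. Apply Lemma~\ref{l:2d} to the disks that they bound, integrate in $y$ and average in $\rho_1$:
\[
 \kappa_{p_n}\delta^{2-p_n}\Esg(\gamma_n)^{p_n-1}\,\omega(r-2\rho)^{m-2}\le(1+\delta/\rho)\,\mu_{p_n}[u_n](\overline B_r(x)).
\]
Let successively $n\to\infty$, $\delta\to0$, $r\to0$ and $\eps\to0$.
\end{proof}

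Let $(\Gamma,v)$ be admissible, with open set $O$, and let $\mu$ be a limit point of $\mu_q[v]$. The constant sequence $v$, the measure $\mu$ and the set $F=\overline\Omega\setminus(O\setminus\Gamma)$ form a configuration in which every point of $\Gamma$ is flat. Lemma~\ref{l:low} and the comparison of measures by their densities \cite[Theorem~2.56]{AFP} give $\mu\ge\vartheta\,\HH^{m-2}\mres\Gamma$. Hence
\begin{equation}\label{e:massle}
 \MM(\Gamma,v)\le\liminf_{q\nearrow2}\mu_q[v](\Omega).
\end{equation}
Together with Lemma~\ref{l:proj} for $U_0$, this proves the inequality in \eqref{e:main}.

\section{The singular set}\label{s:sing}

Let $w$ be a smooth weight on an open set $O$, bounded above and away from zero, with bounded derivatives. We call $u$ a \emph{$w$-minimizer} if it minimizes $\int w|Du|^p$ among $\NN$-valued maps under compactly supported perturbations. These are the minimizing $p$-harmonic maps for the metric $w^{2/(m-p)}dx^2$. We use the following facts from their regularity theory \cite{HL,L88}; see also \cite{NVV} for Riemannian domains.

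\begin{enumerate}[label=(R\arabic*)]
\item If $\Lambda=\|D\log w\|_\infty$, then $r\mapsto e^{\Lambda r}r^{p-m}\int_{B_r(x)}w|Du|^p$ is nondecreasing.
\item For fixed $p$ and bounded families of weights, if $r^{p-m}\int_{B_r(x)}|Du|^p$ is small enough, then $|Du|\le C_p/r$ on $B_{r/2}(x)$. Thus $u$ is locally Lipschitz outside a relatively closed set $\sing u$.
\item For fixed $p$ and converging weights, a sequence of minimizers with bounded energy has a subsequence which converges strongly in $W^{1,p}_{\loc}$ to a minimizer.
\item If $\HH^{m-2}(\sing u)>0$, then by Federer's dimension reduction some iterated blow-up of $u$ is a nonconstant unweighted minimizer of the form $(z,y)\mapsto\gamma(z/|z|)$.
\end{enumerate}

\begin{prop}\label{p:gap}
There are $\eta=\eta(m,\NN)>0$ and $r_w>0$, both independent of $p\in[3/2,2)$, such that every $w$-minimizer $u$ satisfies
\[
 \mu_p[u](B_r(x))\ge\eta\,r^{m-p}\qquad\text{whenever }x\in\Sigma(u),\ B_r(x)\subset O,\ r<r_w .
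\]
If $w$ is constant, one can take $r_w=\infty$.
\end{prop}

\begin{proof}
Fix $p$. Let $\mathcal F$ be the set of pairs $(w,u)$ on $B_2$ such that $w(0)=1$, the derivatives of $\log w$ of orders $1$ to $3$ are bounded by $1$, $u$ is a $w$-minimizer, and
\begin{equation}\label{e:morrey}
 \mu_p[u](B_s(x))\le\eta_1s^{m-p}\qquad\text{for all balls }B_s(x)\subset B_2 .
\end{equation}
By (R1) and scaling, it suffices to find $\eta_1=\eta_1(m,\NN)>0$ such that $u\in W^{1,2}(B_1)$ for all $(w,u)\in\mathcal F$. The set $\mathcal F$ is compact by (R3). It is stable under rescaling a ball $B_{2s}(x)\subset B_2$ to $B_2$, the weight being normalized again.

The curve $\gamma$ in (R4) is a nonconstant closed geodesic, so its length is at least twice the injectivity radius of $\NN$. Since $(2-p)\int_0^{1/2}t^{1-p}dt\ge1/2$, the corresponding blow-up has $\mu_p$-mass at least $c(m,\NN)$ in $B_1$. The bound \eqref{e:morrey} passes to blow-ups. Hence, if $\eta_1<c(m,\NN)$, then $\HH^{m-2}(\sing u)=0$ throughout $\mathcal F$.

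Given $(w,u)\in\mathcal F$, cover $\sing u\cap\overline B_1$ by finitely many open balls $B_{r_i}(x_i)$ with $x_i\in\overline B_1$, $r_i\le1/4$ and $\sum r_i^{m-2}\le1/2$. By (R2), the gradients of all elements of $\mathcal F$ close to $(w,u)$ are uniformly bounded on $\overline B_1\setminus\bigcup B_{r_i}(x_i)$. By compactness there is thus $L<\infty$, depending on $p$, such that every element of $\mathcal F$ has such a cover, with $|Du|\le L$ on the rest of $B_1$.

Let $I_k=\sup_{\mathcal F}\int_{B_1}\min\{|Du|,k\}^2$, which is finite. By scaling, each ball of the cover contributes at most $r_i^{m-2}I_k$ to this integral. Therefore $I_k\le L^2|B_1|+I_k/2$. Letting $k\to\infty$ gives $\int_{B_1}|Du|^2\le2L^2|B_1|$.
\end{proof}

\begin{prop}\label{p:rect}
Let $((u_n),\mu,F)$ be a configuration. Assume that the maps $u_n$ are $w$-minimizers in an open set $O\subset\Omega$, and that $\Sigma(u_n)\to S=F\cap O$ locally in $O$. Then:
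\begin{enumerate}[label=\textup{(\roman*)}]
\item the density $\Theta(x)=\lim_{r\to0}\mu(\overline B_r(x))/(\omega r^{m-2})$ exists and is locally bounded in $O$, and $\Theta\ge\eta/\omega$ on $S$;
\item $S$ is countably $(m-2)$-rectifiable and $\mu\mres S=\Theta\,\HH^{m-2}\mres S$;
\item $\HH^{m-2}$-a.e.\ $x\in S$ is flat, with the approximate tangent plane of $S$, and $\vartheta(x)\le\Theta(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
By (R1), the function $e^{\Lambda r}r^{2-m}\int_{\overline B_r(x)}w\,d\mu$ is nondecreasing in $r$. By Proposition~\ref{p:gap},
\begin{equation}\label{e:ahl}
 \mu(\overline B_r(x))\ge\eta r^{m-2}\qquad\text{for }x\in S,\ r<\min\{r_w,\dist(x,\partial O)\}.
\end{equation}
This proves (i). The measure $\mu\mres S$ has positive finite density almost everywhere, so (ii) follows from Preiss's theorem \cite{Pre}.

At a.e.\ $x\in S$, the blow-ups of $\mu$ converge to $\Theta(x)\HH^{m-2}\mres T$, where $T$ is the approximate tangent plane. By \eqref{e:ahl}, no points $x_k\to x$ of $S$ can then satisfy $\dist(x_k,T)\ge\eps|x_k-x|>0$. So $x$ is flat, and Lemma~\ref{l:low} gives the inequality.
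\end{proof}

The function $\vartheta$ is Borel measurable on the set of these flat points, because $\Esg((u_n)_\#c)$ is locally constant as a function of the circle $c$.

\section{Construction of competitors}\label{s:comp}

Throughout this section $((u_n),\mu,F)$ is an arbitrary configuration. No minimality is assumed.

\subsection{Mollification at a well-chosen scale}

\begin{lemma}\label{l:moll}
Let $E\subset\overline\Omega$ be compact, let $d>0$ and put $f=\dist(\cdot,F)$. For large $n$ there are maps $U_n\in W^{1,2}(\Omega,\BB)$ with trace $g$ such that $U_n=u_n$ on $\{f\ge3d\}$ and
\[
 \limsup_{n\to\infty}\DD(U_n,E)\le C\mu(E\cap\{f\le3d\}).
\]
The constant $C$ does not depend on $d$, $E$ or the configuration.
\end{lemma}

\begin{proof}
Write $u=u_n$ and $p=p_n$, where $n$ is so large that $2-p<1/8$ and $u\in W^{1,2}(\Omega\cap\{f>d\})$. Extend $u$ by $U_0$ outside $\Omega$. Let $\psi$ be a mollifier supported in $B_1$. For $s\in(2d,3d)$ and $\tau\in(0,2-p)$, define
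\[
 \ell=\min\{d,(s-f)_+\},\qquad h=\tau\ell,\qquad V(x)=\int u(x+h(x)\xi)\psi(\xi)\,d\xi,
\]
\[
 U=V+\Bigl(1-\frac{\dist(\cdot,\partial\Omega)}{\tau d}\Bigr)_+(U_0-V).
\]
The map $V$ is Lipschitz on $\{f<3d/2\}$. On $\Omega\cap\{f>5d/4\}$ it is an average of compositions of $u$ with uniformly bilipschitz maps into $\Omega\cap\{f>d\}$. Hence $U\in W^{1,2}(\Omega,\BB)$. It has trace $g$, and it equals $u$ where $h=0$.

Let $L=\{x\in\Omega:\dist(x,\partial\Omega)<\tau d\}$, and note that $h=\tau d$ on $L$. Put $W=|Du|+|DU_0|$ and
\[
 M(x)=\sup_{0<r\le2(2-p)\ell(x)}\fint_{B_r(x)}W .
\]
Almost everywhere on $\{h>0\}$ we have
\begin{equation}\label{e:point}
 |DU|\le C/h+\mathbf 1_L|DU_0|,\qquad \dist(U,\NN)\le ChM .
\end{equation}
The first estimate is immediate. For the second, a fixed proportion of $B_{2h}(x)$ lies in $\Omega$, where $u\in\NN$, so the Poincar\'e inequality gives $\dist(V(x),\NN)\le ChM$. If $x\in L$, a fixed proportion of $B_{2h}(x)$ also lies outside $\Omega$, where $u=U_0$. Then the Poincar\'e inequality and the pointwise bound $\fint_{B_{2h}(x)}|U_0-U_0(x)|\le ChM$ give $|U_0(x)-V(x)|\le ChM$.

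Since $\chi$ vanishes near $\NN$, \eqref{e:point} yields
\[
 \DD(U,E)\le2\int_L|DU_0|^2+C\int_{E\cap\{\tau\ell M\ge c\}}\frac{dx}{(\tau\ell)^2}.
\]
The first term tends to $0$ as $n\to\infty$, uniformly in $\tau$. We average the second in $\tau$ against the probability density $(2-p)^{p-1}\tau^{1-p}$ on $(0,2-p)$. Since $(2-p)^{p-1}\le C(2-p)$, the average is at most
\[
 C(2-p)\int_{E\cap\{\ell>0\}}\frac1{\ell^2}\int_{c/(\ell M)}^\infty\frac{d\tau}{\tau^{1+p}}\,dx
 \le C(2-p)\int_{E\cap\{\ell>0\}}\ell^{p-2}M^p\,dx .
\]
Let $E_n$ be the $2(2-p)d$-neighborhood of $E\cap\{f\le3d\}$. The balls in the definition of $M(x)$ lie in $E_n$, and on them $\ell$ is comparable to $\ell(x)$. So $\ell^{(p-2)/p}M$ is at most $C$ times the maximal function of $\ell^{(p-2)/p}W\mathbf 1_{E_n\cap\{\ell>0\}}$. By the maximal theorem, whose constant is uniform for $p\in[3/2,2]$, the last expression is at most
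\[
 C(2-p)\int_{E_n\cap\{\ell>0\}}\ell^{p-2}W^p\,dx .
\]
Finally, for each $x$ the average of $\ell^{p-2}\mathbf 1_{\{\ell>0\}}$ over $s\in(2d,3d)$ is at most $Cd^{p-2}$. Hence some choice of $s$ and $\tau$ gives
\[
 \DD(U,E)\le Cd^{p-2}(2-p)\int_{E_n}W^p\,dx+o(1).
\]
As $d^{p_n-2}\to1$ and $DU_0\in L^2$, the conclusion follows from the weak* convergence of $\mu_{p_n}[u_n]$.
\end{proof}

\subsection{Replacement in cylinders}
The constant in Lemma~\ref{l:moll} is not sharp. We now recover the sharp constant at flat points.

\begin{prop}\label{p:comp}
Let $F_1\subset F$ be a Borel set of flat points, and let $\beta$ be a finite measure on $\Omega$ such that
\[
 \vartheta(x)\le\liminf_{r\to0}\frac{\beta(\overline B_r(x))}{\omega r^{m-2}},\qquad\vartheta(x)<\infty\qquad\text{for all }x\in F_1 .
\]
For each $\sigma>0$ there is an admissible pair $(\Gamma,v)$ such that
\[
 \limsup_{q\nearrow2}\mu_q[v](\Omega)\le\beta(\Omega)+C\mu(F\setminus F_1)+\sigma .
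\]
\end{prop}

\begin{proof}
Fix $\eps\in(0,1/20)$.

\step{Step 1. A covering.}
For $\mu$-a.e.\ $x$ there are arbitrarily small $r$ such that
\begin{equation}\label{e:doub}
 \mu(B_{(1-3\eps)r}(x))\ge(1-3\eps)^{m+1}\mu(\overline B_r(x)).
\end{equation}
Indeed, at any other point $\mu(B_r(x))=O(r^{m+1})$, and such points form a $\mu$-null set. By the Vitali--Besicovitch theorem, there are finitely many disjoint balls $\overline B_{r_i}(x_i)\subset\Omega$, centered on $F_1$, which cover $F_1$ up to a set of $\mu$-measure $\eps$ and satisfy \eqref{e:flat}, \eqref{e:doub} and
\[
 \vartheta(x_i)\,\omega r_i^{m-2}\le(1+\eps)\beta(\overline B_{r_i}(x_i)).
\]
Let $E$ be the complement in $\overline\Omega$ of the cylinders $\{|z|<\eps r_i,\ |y|<(1-3\eps)r_i\}$, each written in the coordinates of its ball. By \eqref{e:flat} and \eqref{e:doub},
\[
 \mu(E\cap F)\le\mu(F\setminus F_1)+\eps+C\eps\mu(\overline\Omega).
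\]
Apply Lemma~\ref{l:moll} with $d$ small, and then \emph{fix} a large $n$. We obtain $U_n$ such that
\begin{equation}\label{e:DE}
 \DD(U_n,E)\le C\mu(F\setminus F_1)+C\eps(1+\mu(\overline\Omega)).
\end{equation}
Moreover, in each ball, $U_n=u_n$ on the set \eqref{e:shell}. Since the values of $\Esg$ are discrete, we may also assume that the class of $u_n$ on the circles of that set has singular energy at most $\vartheta(x_i)$.

\step{Step 2. Modification in one ball.}
Consider one of the balls, $B=\overline B_r(x)$, and put $\rho=\eps r$. By Fubini's theorem, choose $\rho_1\in(\rho,2\rho)$ and $R_3\in(r-3\rho,r-2\rho)$ such that $U_n$ is of class $W^{1,2}$ on the boundary of the cylinder $Z=\{|z|<\rho_1,\ |y|<R_3\}$ and
\begin{equation}\label{e:face}
 \int_{\{|z|<\rho_1,\,|y|=R_3\}}\chi(U_n)|DU_n|^2\,d\HH^{m-1}\le\frac C\rho\,\DD(U_n,E\cap B).
\end{equation}
We redefine $U_n$ inside $Z$. Let $b(\zeta,y)=u_n(\rho_1\zeta,y)$ for $\zeta\in\Sph^1$ and $|y|<R_3$. For $|y_0|<R_3$ and $\rho_1/2<|z|<\rho_1$, set
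\[
 H(z,y)=b\bigl(z/|z|,(1-t)y_0+ty\bigr),\qquad t=2|z|/\rho_1-1 .
\]
The integral over $y_0$ of the Dirichlet energy of $H$ is finite, as one sees by changing the variable $y$ when $t\ge1/2$ and the variable $y_0$ when $t\le1/2$. So for a.e.\ $y_0$ the map $H$ is of class $W^{1,2}$. Its trace on $\{|z|=\rho_1\}$ is that of $U_n$. Its trace on $\{|z|=\rho_1/2\}$ is the $W^{1,2}$ loop $b(\cdot,y_0)$, which does not depend on $y$ and has singular energy at most $\vartheta(x)$.

By the definition of $\Esg$, there are closed geodesics $\gamma_1,\dots,\gamma_k$ of constant speed and lengths $\lambda_j\ge c$, with $\sum\lambda_j^2/(4\pi)\le\vartheta(x)$, and an $\NN$-valued extension $\varphi$ of this loop to $\{|z|<\rho_1/2\}$ with the following form. On disjoint small disks $\{|z-z_j|<2\kappa\}$ it equals $\gamma_j((z-z_j)/|z-z_j|)$, and it is of class $W^{1,2}$ away from the points $z_j$. (If the loop is contractible, then $k=0$.) Set $H(z,y)=\varphi(z)$ for $|z|<\rho_1/2$. The Dirichlet energies of $H$ and $\varphi$ away from the points $z_j$ may be very large, but they are finite, and we will need nothing more.

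Let $R_1=r-7\rho$. Choose $R_2\in(r-6\rho,r-5\rho)$ so that the annular part of $H$ has a $W^{1,2}$ restriction to $\{|y|=R_2\}$, compatible with its lateral traces. On $Z\cap\{|y|\le R_2\}$ define $U=H$, except in the \emph{cores}
\[
 \{|z-z_j|<\kappa(y)\},\qquad \kappa(y)=\kappa\,\frac{(|y|-R_1)_+}{2\rho}\le\kappa,
\]
where we put $U=H\,|z-z_j|/\kappa(y)$. In a core $|DU|\le C\lambda_j/\kappa(y)$, and outside the cores $\chi(U)=0$. Hence the integral of $\chi(U)|DU|^2$ in $z$ vanishes for $|y|\le R_1$, and it is at most $C\vartheta(x)$ for $R_1<|y|\le R_2$. Since $\log\kappa(y)$ is integrable on $\{R_1<|y|<R_2\}$, the map $U$ is of class $W^{1,2}$ outside
\[
 Y_B=\bigcup_{j=1}^k\{|z-z_j|\le\kappa,\ |y|\le R_1\}.
\]

It remains to fill $Z\cap\{R_2<|y|<R_3\}$. In polar coordinates for $y$, this set is uniformly bilipschitz equivalent to $\mathcal R\times r\Sph^{m-3}$, where $\mathcal R=\{|z|<\rho_1\}\times(R_2,R_3)$ is a three-dimensional cylinder whose radius and height are comparable to $\rho$. The map is already defined, and of class $W^{1,2}$, on $\partial\mathcal R\times r\Sph^{m-3}$. We extend it by radial projection from the center $o$ of $\mathcal R$, keeping the last variable fixed.

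The gradient of this projection is at most $C\rho/|\cdot-o|$, which is square integrable in three dimensions. So the extension is of class $W^{1,2}$, and its $\DD$-cost is at most $C\rho$ times the corresponding integral over the boundary. The lateral face contributes nothing, the face $\{|y|=R_2\}$ contributes at most $C\vartheta(x)r^{m-3}$, and the face $\{|y|=R_3\}$ is controlled by \eqref{e:face}. Altogether
\begin{equation}\label{e:DZ}
 \DD(U,Z\setminus Y_B)\le C\DD(U_n,E\cap B)+C\eps\,\vartheta(x)r^{m-2}.
\end{equation}

\step{Step 3. Projection onto $\NN$.}
Perform Step~2 in each ball, keep $U=U_n$ elsewhere, and let $Y$ be the union of the sets $Y_B$. The complement of the cylinders $Z$ lies in $E$. So \eqref{e:DE} and \eqref{e:DZ} give
\[
 \DD(U,\Omega\setminus Y)\le C\mu(F\setminus F_1)+C\eps\bigl(1+\mu(\overline\Omega)+\beta(\Omega)\bigr).
\]
The trace of $U$ on $\partial(\Omega\setminus Y)$ is $\NN$-valued. We define $v$ in $\Omega\setminus Y$ by Lemma~\ref{l:proj}, and put $v=U$ in $Y$. A computation in polar coordinates shows that, as $q\nearrow2$,
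\[
 \mu_q[v]\mres Y_B\rightharpoonup\sum_j\frac{\lambda_j^2}{4\pi}\,\HH^{m-2}\mres\{z=z_j,\ |y|<R_1\}.
\]
Adding these flat disks to the submanifold given by Lemma~\ref{l:proj}, we obtain an admissible pair. Their total contribution is at most $\sum_i\vartheta(x_i)\omega r_i^{m-2}\le(1+\eps)\beta(\Omega)$. It now suffices to take $\eps$ small.
\end{proof}

\begin{cor}\label{c:upper}
We have $\limsup_{p\nearrow2}\ee_p\le\mm$. Moreover, under the assumptions of Proposition~\ref{p:comp},
\begin{equation}\label{e:key}
 \mm\le\beta(\Omega)+C\mu(F\setminus F_1).
\end{equation}
\end{cor}

\begin{proof}
Inequality \eqref{e:key} follows from Proposition~\ref{p:comp} and \eqref{e:massle}. Next, given an admissible pair $(\Gamma,v)$, apply Proposition~\ref{p:comp} to the configuration used for \eqref{e:massle}, with $F_1=\Gamma$ and $\beta=\vartheta\,\HH^{m-2}\mres\Gamma$. Since $\mu(F\setminus\Gamma)=0$, this gives competitors showing that $\limsup_{p\nearrow2}\ee_p\le\MM(\Gamma,v)+\sigma$ for every $\sigma>0$.
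\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

By Corollary~\ref{c:upper}, along a subsequence we have $\mu_{p_n}[u_n]\rightharpoonup\mu_*$ with
\begin{equation}\label{e:up}
 \mu_*(\overline\Omega)=\lim_{n\to\infty}\ee_{p_n}\le\mm .
\end{equation}
We may assume that $\Sigma(u_n)$ converges locally in $\Omega$ to a set $S$. There are countably many free homotopy classes of loops $c$ in $\Omega\setminus S$, so we may also assume that $\Esg((u_n)_\#c)$ converges in $[0,\infty]$ for each of them. Then $\vartheta$ does not change when we pass to further subsequences.

Proposition~\ref{p:rect} applies with $w=1$, $O=\Omega$ and $F=S\cup\partial\Omega$. It shows that
\[
 \beta:=\vartheta\,\HH^{m-2}\mres S\le\mu_* .
\]
If $\mu_*(\partial\Omega)=0$, then \eqref{e:key} and \eqref{e:up} immediately give $\mu_*=\beta$. In general $\mu_*$ can charge $\partial\Omega$, where the constant in \eqref{e:key} is not sharp. We therefore modify the sequence first.

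\step{Step 1. Moving the energy away from the boundary.}
Fix a smooth open set $A\Subset\Omega$ with $\mu_*(\partial A)=0$, and $\eps\in(0,1)$. Lemma~\ref{l:collar}, with $g_n=g_n'=g$ and $\eps^2$ in place of $\eps$, gives maps $\hat u_n$ with trace $g$ that coincide with $u_n$ near $\overline A$. There is a neighborhood $N$ of $\partial\Omega\cup\partial A$ such that, for large $n$,
\[
 \mu_{p_n}[\hat u_n](N)\le2\eps^2,\qquad \mu_{p_n}[\hat u_n](\Omega)\le\ee_{p_n}+\eps^2 .
\]
Choose a smooth weight $w$ with $1\le w\le1/\eps$, equal to $1/\eps$ near $\partial\Omega\cup\partial A$ and to $1$ outside $N$. Let $u_n'=u_n$ in $A$. In $\Omega\setminus\overline A$, let $u_n'$ minimize $\int w|Du|^{p_n}$ among $\NN$-valued maps with the boundary values of $\hat u_n$. Comparison with $\hat u_n$ gives
\[
 \mu_{p_n}[u_n'](A)+\int_{\Omega\setminus A}w\,d\mu_{p_n}[u_n']\le\ee_{p_n}+3\eps .
\]
Along a subsequence, $\mu_{p_n}[u_n']\rightharpoonup\mu'$. Since $\mu_*(\partial A)=0$, we obtain
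\begin{equation}\label{e:prime}
 \mu'\mres A=\mu_*\mres A,\qquad \mu'(\overline\Omega)\le\mu_*(\overline\Omega)+3\eps,\qquad
 \mu'(\partial\Omega\cup\partial A)\le\eps\bigl(\mu_*(\overline\Omega)+3\bigr).
\end{equation}

\step{Step 2. Identification of the limit measure.}
We may assume that $\Sigma(u_n')\to S'$ locally in $O=\Omega\setminus\partial A$. Then $((u_n'),\mu',F')$, with $F'=S'\cup\partial A\cup\partial\Omega$, is a configuration. The maps $u_n'$ are weighted minimizers in $O$, the weight being $1$ in $A$ and $w$ elsewhere. Let $\vartheta'$ be the associated function. By Proposition~\ref{p:rect},
\[
 \beta':=\vartheta'\,\HH^{m-2}\mres S'\le\mu',
\]
and $\beta'=\beta$ in $A$.

Let $F_1$ be the set of flat points $x\in S'$ given by Proposition~\ref{p:rect} at which $\beta'$ has density $\vartheta'(x)$. Since $S'$ is rectifiable and $\mu'\mres S'\ll\HH^{m-2}$, we have $\mu'(S'\setminus F_1)=0$. By \eqref{e:key} and \eqref{e:prime},
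\[
 \mm\le\beta'(\Omega)+C\mu'(\partial\Omega\cup\partial A)
 \le\mu_*(\overline\Omega)-(\mu_*-\beta)(A)+C\eps\bigl(\mu_*(\overline\Omega)+1\bigr).
\]
Let $\eps\to0$, let $A$ exhaust $\Omega$, and compare with \eqref{e:up}. We find
\[
 \mu_*(\overline\Omega)=\mm,\qquad \mu_*\mres\Omega=\vartheta\,\HH^{m-2}\mres S .
\]
The first identity holds along a subsequence of any sequence $p_n\nearrow2$, which proves \eqref{e:main}. By the second identity and \eqref{e:ahl}, $S=S_*$, which is (i). Also $\vartheta=\Theta\ge\eta/\omega$ a.e.\ on $S$. A convergent sequence of values of $\Esg$ is eventually constant, so (ii) follows with $\theta=\vartheta$.

\step{Step 3. Stationarity.}
This is the argument of Ambrosio and Soner \cite{AS}. The rescaled stress-energy tensors
\[
 T_n=(2-p_n)\Bigl(\frac{|Du_n|^{p_n}}{p_n}\,\mathrm{Id}-|Du_n|^{p_n-2}Du_n^{\mathrm T}Du_n\Bigr)
\]
are divergence free, and $|T_n|\,dx\le C\mu_{p_n}[u_n]$. Any weak* limit point in $\Omega$ has the form $\mathbf A\mu_*$, where $\mathbf A$ is symmetric, $\mathbf A\le\mathrm{Id}$, $\operatorname{tr}\mathbf A=m-2$ and $\operatorname{div}(\mathbf A\mu_*)=0$.

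Blowing up at $\mu_*$-a.e.\ $x$, with tangent plane $T$, gives $\int_T\mathbf A(x):D\xi\,d\HH^{m-2}=0$ for all test vector fields $\xi$. So $\mathbf A(x)$ vanishes on the normal directions. Its remaining $m-2$ eigenvalues are at most $1$ and have sum $m-2$. Hence $\mathbf A(x)$ is the orthogonal projection onto the tangent directions, which proves (iii).

Finally, let $m=3$. The density of the varifold is bounded below on its support, and $\theta$ takes finitely many values on each compact set. By the theorem of Allard and Almgren \cite[p.~89]{AA}, applied as in \cite[Section~5]{BVV}, a stationary one-dimensional varifold with these properties is locally a finite sum of segments with constant multiplicities. This is (iv). \qed

\section{Convergence to a harmonic map}\label{s:finite}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
(i) On a ball $B_{\varrho/2}(x)$ such that $B_\varrho(x)\subset B_{2r}\setminus\Sigma(u)$, the map $u$ lifts to a $p$-minimizer $\tilde u$ with values in $\widetilde\NN$. This manifold is compact and simply connected, and we embed it isometrically in a Euclidean space. By \eqref{e:HL} without the factor $1/(2-p)$, the map $\tilde u$ is a bounded quasiminimizer of the unconstrained $p$-energy, with a constant independent of $p$.

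As in \cite{HKL}, the Caccioppoli inequality for quasiminimizers and Gehring's lemma \cite[Chapter~6]{Giu} apply, with constants that are uniform for $p\in[3/2,2]$. They give $s>2$ and $p_0<2$ such that
\begin{equation}\label{e:geh}
 \int_{B_{\varrho/4}(x)}|Du|^s\le C\varrho^{m-s}\qquad\text{for }p_0\le p<2 .
\end{equation}
Let $d=\min\{\dist(\cdot,\Sigma(u)),r/4\}$ and $\Lambda=\mu_p[u](B_{2r})$. For $\varrho\le r/4$, Proposition~\ref{p:gap} shows that a $\varrho$-separated subset of $\Sigma(u)\cap B_{7r/4}$ has at most $C\Lambda\varrho^{p-m}$ points. Hence
\[
 |B_{3r/2}\cap\{d<\varrho\}|\le C\Lambda\varrho^p .
\]
The assertion is trivial for $t<4/r$. For $t\ge4/r$, \eqref{e:geh} and a Whitney covering give
\[
 \int_{B_r\cap\{d\ge1/t\}}|Du|^s\le C\int_{B_{3r/2}\cap\{d\ge1/(2t)\}}d^{-s}\le C\Lambda t^{s-p}+Cr^{m-s}.
\]
We conclude by Chebyshev's inequality on $\{d\ge1/t\}$ and the volume bound on $\{d<1/t\}$.

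(ii) By Theorem~\ref{t:main}(i) and \eqref{e:geh}, the sequence $(u_n)$ is eventually bounded in $W^{1,s}$ on each compact subset of $\Omega\setminus S_*$. A subsequence converges weakly there to a map $u_*$.

Let $K\Subset\Omega\setminus S_*$ be open, and let $v$ be an $\NN$-valued $W^{1,2}_{\loc}$ map equal to $u_*$ outside $K$. Choose a smooth open set $K'$ with $K\Subset K'\Subset\Omega\setminus S_*$ such that, along a subsequence, $u_n|_{\partial K'}$ is bounded in $W^{1,2}$ and converges in $L^2$ to $u_*|_{\partial K'}$. Luckhaus's lemma \cite{L88,L93} joins these two traces by $\NN$-valued maps, in layers whose thickness and Dirichlet energy tend to $0$. We obtain maps $v_n\in W^{1,2}(K',\NN)$ with $v_n=u_n$ on $\partial K'$ and $\limsup\int_{K'}|Dv_n|^2\le\int_{K'}|Dv|^2$. By the $W^{1,s}$ bound, the minimality of $u_n$ and Young's inequality,
\[
 \limsup_{n\to\infty}\int_{K'}\frac{|Du_n|^2}2=\limsup_{n\to\infty}\int_{K'}\frac{|Du_n|^{p_n}}{p_n}
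 \le\limsup_{n\to\infty}\int_{K'}\frac{|Dv_n|^2}{2}\le\int_{K'}\frac{|Dv|^2}2 .
\]
So $u_*$ is minimizing in $K$, and the choice $v=u_*$ gives strong convergence in $W^{1,2}_{\loc}(\Omega\setminus S_*)$.

Since $|S_*|=0$, assertion (i) yields convergence in $W^{1,q}_{\loc}(\Omega)$ and $Du_*\in L^{2,\infty}_{\loc}(\Omega)$. Along subsequences, $u_n\to u_*$ uniformly on almost every small translate of a circle in $\Omega\setminus S_*$. The formula for $\theta$ therefore follows from Theorem~\ref{t:main}(ii).

(iii) For a.e.\ $t$, the domain $\Omega'$ is smooth, $\mu_*(\partial\Omega')=0$, and along a subsequence $u_n\to u_*$ in $W^{1,3/2}(\partial\Omega')$. For a bounded map $b$ on $\partial\Omega'$,
\[
 |b|^2_{W^{1/2,2}}\le(2\|b\|_\infty)^{1/2}\,|b|^{3/2}_{W^{2/3,3/2}}\le C(\Omega')\|b\|_\infty^{1/2}\|b\|^{3/2}_{W^{1,3/2}}.
\]
So $g_n=u_n|_{\partial\Omega'}$ converges to $g'=u_*|_{\partial\Omega'}$ in $W^{1/2,2}$. Applying Lemma~\ref{l:collar} in both directions gives $\ee_{p_n}(\Omega',g_n)-\ee_{p_n}(\Omega',g')\to0$. The first term equals $\mu_{p_n}[u_n](\Omega')$, which tends to $\mu_*(\Omega')$. The second tends to $\mm(\Omega',g')$ by \eqref{e:main}.
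\end{proof}

\section{A target for which compactness fails}\label{s:counter}

In our example the concentration set is the boundary of a triangle. The homotopy class of the minimizer along a path through the triangle is a free parameter, essentially a point of $\Z^2$. The boundary datum imposes infinitely many conditions on it, each of which saves energy. Any finite number of these conditions can be met, but only by points that go to infinity.

\subsection{Visible lattice points}
A vector in $\Z^2$ is \emph{primitive} if its coordinates are coprime. The following lemma uses the classical method for constructing simultaneously visible lattice points; see \cite{HS}.

\begin{lemma}\label{l:lattice}
There are points $\xi_1=(0,0)$, $\xi_2=(1,0)$, $\xi_3,\xi_4,\dots$ of $\Z^2$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $N$ there is $\xi\in\Z^2$ such that $\xi_j-\xi$ is primitive for all $j\le N$.
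\item For every $y\in\Z$ there is $N$ such that no $\xi=(x,y)$ makes $\xi_j-\xi$ primitive for all $3\le j\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $\Z=\{y_1,y_2,\dots\}$. Choose primes $q_l>l+1$ and integers $n_l$ with $n_l\equiv0\pmod{(l+1)!}$ and $n_l\equiv y_l\pmod{q_l}$. Let $(\xi_j)_{j\ge3}$ enumerate the points $(i,n_l)$ with $l\ge1$ and $0\le i<q_l$. For each $x$, one of the vectors $(i,n_l)-(x,y_l)$ is divisible by $q_l$. This proves (b).

Modulo a prime $q$, the second coordinates of the points $\xi_j$ lie among $0,n_1,\dots,n_{q-2}$, so they omit a residue class. Take $\xi=(-1,y)$. The first coordinates of $\xi_j-\xi$, $j\le N$, are nonzero, so only finitely many primes divide one of them. By the Chinese remainder theorem, we can choose $y$ in an omitted class modulo each of these primes. This proves (a).
\end{proof}

\subsection{The target and the boundary datum}
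Consider the finitely presented group
\[
 G=(\Z^2\rtimes SL_2(\Z))\times\Z^3 ,
\]
and let $\phi=(\phi_1,\phi_2,\phi_3):G\to\Z^3$ be the projection. Write $t_\xi$ for the translation by $\xi\in\Z^2$, and let $e_1,e_2,e_3$ be the basis of $\Z^3$. The conjugacy class of $\alpha_k=(t_{(1,0)},e_k)$ consists of the elements $(t_\xi,e_k)$ with $\xi$ primitive.

Let $\NN$ be a closed four-manifold with $\pi_1(\NN,y_0)=G$. Choose disjoint embedded loops in the free homotopy classes of $\alpha_1,\alpha_2,\alpha_3$. Choose a smooth map $\Phi=(\Phi_1,\Phi_2,\Phi_3):\NN\to(\R/2\pi\Z)^3$ which induces $\phi$ and sends the $k$-th loop diffeomorphically onto the $k$-th coordinate circle. We give $\NN$ the metric $\Phi^*(\text{flat metric})+\mathfrak q$, where $\mathfrak q$ is a smooth nonnegative quadratic form that vanishes exactly on the vectors tangent to the three loops.

Then $\Phi$ is $1$-Lipschitz. A class with $\phi(\gamma)\ne0$ has $\lambda(\gamma)\ge2\pi$, with equality only for the classes of $\alpha_k^{\pm1}$. Consequently $\Esg(\alpha_k)=\pi$, and
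\begin{equation}\label{e:rigid}
 \phi(\gamma)=e_k\ \text{ and }\ \Esg(\gamma)\le\pi\quad\Longrightarrow\quad\gamma=(t_\xi,e_k)\ \text{with }\xi\text{ primitive}.
\end{equation}
Since $(x,y)=(x,1)+(1,y)-(1,1)$, we also have $\Esg(t_\xi,e_k)\le3\pi$ for every $\xi\in\Z^2$.

Let $Q=(-3,3)\times(0,1)$ and $\Omega=Q\times(-3,3)$. We write $x=(x',x_3)$ and identify $Q$ with $Q\times\{0\}$. Let $\Delta$ be the open triangle with vertices
\[
 A_1=(0,0),\qquad A_2=(1,0),\qquad A_3=(1/2,1),
\]
and sides $L_1=[A_1,A_3]$, $L_2=[A_2,A_3]$ and $L_3=[A_1,A_2]\subset\partial Q$. Let $Q_1$ and $Q_2$ be the components of $Q\setminus\overline\Delta$ adjacent to $L_1$ and $L_2$.

For $j=1,2$ put $I_j=\partial Q_j\cap\partial Q$, and $\tau_j=\min\{1,\dist(\cdot,L_j)\}$ on $\overline Q_j$. Divide $L_3$ into consecutive intervals $I_3,I_4,\dots$ accumulating at $A_2$, and on each of them let $\tau_j$ be the distance to its endpoints. Set
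\[
 h_1=(t_{\xi_1},e_1),\qquad h_2=(t_{\xi_2},e_2),\qquad h_j=(t_{\xi_j},e_3)\quad(j\ge3).
\]
Let $c_j:\R\to\NN$ be a smooth loop which represents $h_j$ and equals $y_0$ outside $(-1,1)$. We define
\[
 g(x',x_3)=c_j\bigl(x_3/\tau_j(x')\bigr)\quad\text{for }x'\in I_j,\qquad g=y_0\quad\text{for }x_3=\pm3 .
\]
Let $g_j$ be the map equal to $g-y_0$ above $I_j$ and to $0$ elsewhere. Its gradient is bounded by a constant, depending on $c_j$, over the distance to the endpoints of $I_j$. So $g_j\in W^{1,3/2}\cap L^\infty\subset W^{1/2,2}$. For $j\ge3$, by scaling, $\|g_j\|_{W^{1/2,2}}$ tends to $0$ with $|I_j|$. We choose the lengths to decrease so fast that
\begin{equation}\label{e:summ}
 \sum_j\|g_j\|_{W^{1/2,2}}<\infty,\qquad\sum_j(1+\|c_j'\|_\infty^2)|I_j|<\infty .
\end{equation}
Then $g\in W^{1/2,2}(\partial\Omega,\NN)$, and $g$ is locally Lipschitz away from $A_2$ and the endpoints of the arcs $I_j$.

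\subsection{Proof of Theorem~\ref{t:counter}}
Let $K=[-2,\frac52]\times[\frac14,\frac34]\times[-2,2]$. Suppose that $p_n\nearrow2$ and that $u_n$ are minimizers with $\int_K|Du_n|$ bounded. We may assume that $\mu_{p_n}[u_n]\rightharpoonup\mu_*$ and $\mu_{p_n}[\Phi_k\circ u_n]\rightharpoonup\mu^k$ on $\overline\Omega$ for $k=1,2,3$.

\step{Step 1. We prove that $\mu_*(\overline\Omega)\le\pi\HH^1(\partial\Delta)$.}
Given $N\ge2$, take $\xi$ as in Lemma~\ref{l:lattice}(a), and let $c_0$ be a loop as above representing $h_0=(t_\xi,0)$. For $j\ge3$, let $Q_j\subset\Delta$ be the isosceles triangle with base $I_j$ and a small base angle $\alpha$. Extend $\tau_j$ to $Q_j$ as the distance to the two legs divided by $\sin\alpha$. Let $Q_0$ be the rest of $\Delta$, and put $\tau_0=\dist(\cdot,\partial Q_0)$. Define
\[
 v(x',x_3)=c_j\bigl(x_3/\tau_j(x')\bigr)\qquad\text{for }x'\in Q_j,\ j\ge0 .
\]
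This map has trace $g$. Above $Q_j$, its gradient vanishes unless $|x_3|<\tau_j$, and it is at most $C_\alpha\|c_j'\|_\infty/\tau_j$. Hence the $\mu_q[v]$-measure of $Q_j\times(-3,3)$ is at most $C_\alpha(1+\|c_j'\|^2_\infty)|I_j|$ for $j\ge3$. For each $j\ge0$, the limit points of the part of $\mu_q[v]$ above $Q_j$ are bounded by a multiple of $\HH^1\mres(\partial Q_j\cap Q)$.

By \eqref{e:summ}, $v$ is admissible, with $\Gamma$ the union of the open edges that separate $Q_0$ from the other regions. The class around an edge between $Q_0$ and $Q_j$ is that of $(h_jh_0^{-1})^{\pm1}$. Its singular energy is $\pi$ for $j\le N$, and at most $3\pi$ otherwise. Therefore
\[
 \mm\le\pi|L_1|+\pi|L_2|+\frac1{\cos\alpha}\Bigl(\pi|L_3|+2\pi\sum_{j>N}|I_j|\Bigr).
\]
Let $N\to\infty$ and $\alpha\to0$, and use Corollary~\ref{c:upper}.

\step{Step 2. We prove that $\mu^k=\pi\HH^1\mres L_k$ and $\mu_*=\pi\HH^1\mres\partial\Delta$.}
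Since $\Phi$ is $1$-Lipschitz, $|Du_n|^{p}\ge3^{p/2-1}\sum_k|D(\Phi_k\circ u_n)|^p$. Hence $\sum_k\mu^k\le\mu_*$.

Let $L_k=[A,A']$ and $0<t<|L_k|$. If $t\le1$, then $\Omega\cap\partial B_t(A)$ is a hemisphere. For all but countably many $t$, the map $\Phi_k\circ g$ is Lipschitz and of degree $\pm1$ on its boundary. If $t>1$, a polar cap is missing from this hemisphere. On the boundary of the cap $\Phi_k\circ g$ has degree $0$, so we can fill the cap with a fixed Lipschitz map.

Stereographic projection changes the $p_n$-energy by a factor that tends to $1$. So Lemma~\ref{l:2d}, with the circle as target, gives for a.e.\ $t$
\[
 \liminf_{n\to\infty}\frac{2-p_n}{p_n}\int_{\Omega\cap\partial B_t(A)}|D(\Phi_k\circ u_n)|^{p_n}\,d\HH^2\ge\pi .
\]
By Fatou's lemma $\mu^k(B_t(A))\ge\pi t$, and likewise $\mu^k(B_{|L_k|-t}(A'))\ge\pi(|L_k|-t)$. These two open balls are disjoint. By Step~1, all these inequalities are equalities, $\mu_*=\sum_k\mu^k$, and $\mu^k$ is concentrated on the union of the two balls. Each point outside $L_k$ is missed by this union for some rational $t$. The claim follows.

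\step{Step 3. The class of $u_n$ through the triangle.}
For a.e.\ $x'\in Q$, the map $u_n(x',\cdot)$ is a loop based at $y_0$. Let $H_n(x')\in G$ be its class, and set $H_n=h_j$ on $I_j$. For almost every segment $[x',y']$ parallel to a coordinate axis, the boundary of the rectangle $\mathcal R=[x',y']\times[-3,3]$ is mapped to a loop of class $H_n(x')H_n(y')^{-1}$. The same holds for almost every such segment with one endpoint on $\{x_2=0\}$. By Lemma~\ref{l:2d},
\begin{equation}\label{e:rect}
 \kappa_{p_n}\Esg\bigl(H_n(x')H_n(y')^{-1}\bigr)^{p_n-1}
 \le\frac{2-p_n}{p_n}\Bigl(\int_{\mathcal R}|Du_n|^{p_n}+\int_{\partial\mathcal R}|D_\top u_n|^{p_n}\Bigr).
\end{equation}
Let $J\subset\overline Q\setminus\partial\Delta$ be a closed rectangle with sides parallel to the axes. By Step~2 and Fubini's theorem, the average of the right-hand side over the segments contained in $J$ tends to $0$. Since $\Esg\ge d_0$ on $G\setminus\{1\}$, the function $H_n$ is constant on $J$ outside a set whose measure tends to $0$.

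Using chains of such rectangles, we find $k_n\in G$ such that $H_n=k_n$ on $\Delta$ outside a set of measure $o(1)$. In the same sense $H_n=h_j$ on $Q_j$ for $j=1,2$, as one sees by using segments with one endpoint on $I_j$.

The same argument, applied to $\Phi_k\circ u_n$ and $\mu^k$, shows that $\phi_k(H_n)$ does not jump across the sides other than $L_k$. Hence, for large $n$,
\[
 \phi_1(k_n)=\phi_1(h_2)=0,\qquad\phi_2(k_n)=\phi_2(h_1)=0,\qquad\phi_3(k_n)=\phi_3(h_1)=0 .
\]

Now fix $j\ge3$, a compact interval $I$ in the interior of $I_j$, and $b_0>0$ such that $I\times(0,2b_0]\subset\Delta$. Average \eqref{e:rect} over $x'=(s,0)$ and $y'=(s,b)$, with $s\in I$ and $b\in(b_0,2b_0)$. The boundary terms tend to $0$, because $g$ is Lipschitz above $I$ and $\mu_*$ vanishes above $I\times[b_0,2b_0]$. The upper limit of the remaining term is at most
\[
 \mu_*\bigl(I\times[0,2b_0]\times[-3,3]\bigr)/|I|=\pi .
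\]
Thus $\limsup_n\Esg(h_jk_n^{-1})\le\pi$. Since the values of $\Esg$ are discrete, $\Esg(h_jk_n^{-1})\le\pi$ for large $n$. By \eqref{e:rigid}, $k_n=(t_{\zeta_n},0)$ for some $\zeta_n\in\Z^2$, and for each $j\ge3$ the vector $\xi_j-\zeta_n$ is eventually primitive. By Lemma~\ref{l:lattice}(b), the second coordinate of $\zeta_n$ tends to infinity in absolute value. This coordinate equals $\det(\xi_1-\zeta_n,\xi_2-\zeta_n)$, so
\begin{equation}\label{e:det}
 |\det(\xi_1-\zeta_n,\xi_2-\zeta_n)|\to\infty .
\end{equation}

\step{Step 4. Conclusion.}
Let $x_0'=(\frac12,\frac12)\in\Delta$, $x_1'=(-1,\frac12)\in Q_1$ and $x_2'=(2,\frac12)\in Q_2$. For $i=1,2$, let $\ell_i$ be the boundary of the rectangle $[x_0',x_i']\times[-1,1]$, regarded as a loop based at $(x_0',-1)$. Translate both loops by $a\in\R^3$ with $|a|<1/10$. They remain in $K$.

The four rectangles that join their horizontal sides vertically to the faces $\{x_3=\pm3\}$ stay away from $\supp\mu_*$. Apply Lemma~\ref{l:2d} to them and average in $a$. Outside a set of translations of measure $o(1)$, the map $u_n$ is then null-homotopic on the boundaries of all four. By Step~3, outside such a set, the two loops $u_n\circ(\ell_i+a)$, suitably oriented, represent a pair which is simultaneously conjugate to
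\[
 (h_1k_n^{-1},h_2k_n^{-1})=\bigl((t_{\xi_1-\zeta_n},e_1),(t_{\xi_2-\zeta_n},e_2)\bigr).
\]
Since $\int_K|Du_n|$ is bounded, Fubini's theorem allows us to choose $a=a_n$ so that, in addition, the two loops have bounded lengths. As $\NN$ is compact, these pairs then fall into finitely many classes under simultaneous conjugation. But simultaneous conjugation acts on the two translation vectors by one matrix in $SL_2(\Z)$, and so it preserves their determinant. This contradicts \eqref{e:det} and proves Theorem~\ref{t:counter}. \qed

\end{document}
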